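\documentclass[preprint]{elsarticle}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\bfe}{\mathbf e}
\newcommand{\sv}{\mathsf v}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{{\bf Non-symmetric solitary and periodic water waves near streams with critical layers}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two-dimensional steady gravity waves with vorticity on water of finite depth. We prove that every stream with a critical layer below its surface, and no stagnation on the surface, is a limit of non-symmetric solitary waves. It is also a limit of non-symmetric periodic waves of any given period. The waves have the mass flux and the Bernoulli constant of the stream, and their vorticity functions converge to that of the stream in $C^\gamma$, $\gamma<1/2$. For solitary waves the exponent is sharp: if $\gamma>1/2$, then all nearby exponentially localized waves are symmetric.
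\end{abstract}

\maketitle

\section{Introduction}

This paper concerns steady gravity waves with vorticity whose surface has no vertical axis of symmetry. For solitary waves all the classical results point towards symmetry. Craig and Sternberg \cite{CS} proved it for supercritical irrotational waves, and Hur \cite{Hur} extended their theorem to flows with vorticity. Kozlov, Lokharu and Wheeler \cite{KLW} excluded subcritical waves, and it follows that every solitary wave on a unidirectional flow is symmetric. Flows with critical layers are not covered by these results. They carry many kinds of periodic waves (see \cite{Wahlen}, \cite{EEW}, \cite{KK}), which have mostly been found by bifurcation in spaces of even functions.

Kozlov and Lokharu \cite{KL} reduced the problem near a stream to a Hamiltonian system with $N$ degrees of freedom, where $N$ is the number of roots of the dispersion equation. They deduced that most small waves are non-symmetric when $N\ge2$, which requires a critical layer. Their waves are bounded, but are not shown to be periodic or solitary. Non-symmetric periodic waves had been computed by Zufiria \cite{Zufiria}, and they were constructed for a Whitham equation in \cite{MS}. For the Euler equations they were recently obtained by Wang, Yan and Zhou \cite{WYZ}, whose work is the closest to ours. Those waves carry three concentrated vortices per period over a constant background vorticity. The vorticity in the cores is large and is given by a separate function of the stream function near each core. We are not aware of an earlier existence proof for a non-symmetric solitary gravity wave.

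Here we construct such solitary waves near every stream with a critical layer and without surface stagnation, including all the streams for which \cite{KL} gives non-symmetric waves. We also obtain non-symmetric periodic waves of every period. Each wave has a single vorticity function, which is arbitrarily close to that of the stream in $C^\gamma$, $\gamma<1/2$. It may be taken to be a polynomial at the cost of a small change of the mass flux and the Bernoulli constant. For solitary waves the critical layer is necessary by \cite{KLW}. We show that the change of the vorticity function is necessary too, and that it cannot be small in $C^\gamma$ with $\gamma>1/2$.

We place thin cat's-eye vortices on the critical layer and reduce the problem to finitely many equations for their strengths and positions. Several ingredients have a history. Thin cat's eyes near a shear flow, and a regularity threshold for their existence, go back to Lin and Zeng \cite{LZ}; see \cite{FMM} and \cite{GLQ} for later results in a channel. The recovery of the vorticity function by Abel inversion is the device of Bernstein, Greene and Kruskal \cite{BGK}. The passage from point vortices to smooth ones follows the usual pattern of desingularization \cite{SVS}, and the use of three vortices in the periodic case is as in \cite{WYZ}.

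The main difficulty is specific to solitary waves. A stream with a critical layer always supports linear periodic waves, so a row of vortices generally leaves oscillating tails. We have to cancel all of them and keep each vortex at rest, with no help from symmetry. We do this near a stream for which zero is an eigenvalue of the dispersion problem, using a theorem of P\'olya on polynomials with positive coefficients.

Section 2 contains the formulation and the main results, Theorems \ref{T1} and \ref{T2}. The reduction is carried out in Section 3, and the reduced equations are solved in Section 4. Section 5 deals with the case $\gamma>1/2$.

\section{Statement of the Problem}

The water occupies the domain $\mathcal D=\{0<Y<\eta(X)\}$ and has velocity $(\psi_Y,-\psi_X)$. Gravity is normalized to one and there is no surface tension. Given a vorticity function $\omega\in C^3(\RR)$, a mass flux $m$ and a Bernoulli constant $Q$, we denote by $\mathrm P(\omega)$ the problem
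\begin{align}
&\Delta\psi+\omega(\psi)=0\quad\text{in }\mathcal D,\label{eq}\\
&\psi(X,0)=0,\qquad \psi(X,\eta(X))=m,\label{kin}\\
&|\nabla\psi|^2+2\eta=2Q\quad\text{on }Y=\eta(X).\label{bern}
\end{align}
Solutions are of class $C^2$. Put $\Omega(p)=\int_m^p\omega$. For any pair satisfying \eqref{kin} and \eqref{bern}, differentiation of the flow force
\[
\mathcal S(X)=\int_0^\eta\Big[\tfrac12(\psi_Y^2-\psi_X^2)-\Omega(\psi)+Q-Y\Big]dY
\]
gives
\begin{equation}\label{ff}
\mathcal S'(X)=-\int_0^\eta\big(\Delta\psi+\omega(\psi)\big)\psi_X\,dY.
\end{equation}

A \emph{stream} is a solution $(u(Y),d)$ independent of $X$. As in \cite{KL}, we always assume that
\[
k:=u'(d)\ne0.
\]
Then $u'$ and $u''$ have no common zero, by uniqueness for $u''+\omega(u)=0$. The zeros of $u'$ are the \emph{critical layers}. We continue $u$ as a solution slightly beyond $[0,d]$ and fix a compact interval $J$ containing its range in the interior. The \emph{distance} from a solution to the stream is $\|\psi-u\|_{C^2(\overline{\mathcal D})}+\|\eta-d\|_{C^2(\RR)}$.

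A \emph{solitary wave} is a solution, other than a stream, which converges exponentially, together with its first derivatives, to one and the same stream as $X\to\pm\infty$. A wave is \emph{symmetric} if $\eta(X_0+\cdot)$ is even for some $X_0$.

\subsection{Change of variables}

Choose $d_0<d_1<d$ such that $u'\ne0$ on $[d_0,d]$. Let $0\le b\le1$ be a smooth function equal to $1$ on $[0,d_1]$ and to $0$ near $d$, and put $a=(1-b)/u'$, with $a=0$ on $[0,d_1]$. We describe a wave by one function $w$ on the strip $S=\RR\times(0,d)$:
\begin{equation}\label{cv}
X=x,\qquad Y=z-a(z)w(x,z),\qquad \psi=u(z)+b(z)w(x,z).
\end{equation}
Near the surface this is the partial hodograph transform, and $\eta=d-w(\cdot,d)/k$. Since $b+au'=1$, the variables $(z,w)$ are coordinates near the graph of $u$ in the $(Y,\psi)$-plane. Hence pairs $(\psi,\eta)$ close to the stream and satisfying \eqref{kin} correspond to functions $w$ that are small in $C^2(\overline S)$ and vanish at $z=0$. From now on all unknowns and test functions on $S$ vanish at $z=0$.

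To first order, $\psi=u(Y)+w$. Thus, for $F$ supported in $z<d_0$, the equation $\Delta\psi+\omega(\psi)+F=0$ and condition \eqref{bern}, divided by $2k$, take the form
\begin{equation}\label{flat}
\mathcal Aw=(F,0)+\mathcal N(w),
\end{equation}
where
\[
\mathcal Aw=\big(-\Delta w-\omega'(u)w,\ (w_z-\kappa w)|_{z=d}\big),\qquad
\kappa=\frac1{k^2}-\frac{\omega(m)}k .
\]
The operator $\mathcal N$ is local and at least quadratic. Its two components involve derivatives of $w$ of order at most two and one, respectively. For $z\le d_1$ the first component is $\omega(u+w)-\omega(u)-\omega'(u)w$ and contains no derivatives.

\subsection{Dispersion equation}

Separation of variables in $\mathcal Aw=0$ leads to
\begin{equation}\label{SL}
-\varphi''-\omega'(u)\varphi=\mu\varphi,\qquad\varphi(0)=0,\quad\varphi'(d)=\kappa\varphi(d),
\end{equation}
which is associated with the form
\[
\fb(\varphi,\phi)=\int_0^d\big(\varphi'\phi'-\omega'(u)\varphi\phi\big)dz-\kappa\varphi(d)\phi(d).
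\]
Let $\mu_1<\mu_2<\cdots$ be the eigenvalues and $\varphi_j$ the orthonormal eigenfunctions. The latter are uniformly bounded, and $\sqrt{\mu_j}\sim\pi j/d$. We denote by $N$ the number of negative eigenvalues and write $\mu_l=-\xi_l^2$, $\xi_l>0$, for $l\le N$.

The construction will be performed for streams such that
\begin{equation}\label{C}
u'>0\ \text{ on }[0,y_0),\qquad u'(y_0)=0\qquad\text{for some }y_0\in(0,d).
\end{equation}
Put $u_0=u(y_0)$ and $\alpha=\omega(u_0)/2>0$. We have $u'^2=U(u)$, where $U=k^2-2\Omega$ is negative just above $u_0$. Therefore $u\le u_0$ on $[0,d]$ and $u_0>\max\{0,m\}$.

\begin{lemma}\label{L1}
If \eqref{C} holds, then $N\ge1$, and $\varphi_j(y_0)\ne0$ whenever $\mu_j\le0$.
\end{lemma}

\begin{proof}
The function $\phi$ equal to $u'$ on $(y_0,d)$ and to zero elsewhere has $\fb(\phi,\phi)=ku''(d)-\kappa k^2=-1$, so $N\ge1$. Suppose that $\mu_j\le0$ and that the first positive zero $y_1$ of $\varphi_j$ lies in $(0,y_0]$. We may take $\varphi_j>0$ on $(0,y_1)$. Integrating $(u'\varphi_j'-u''\varphi_j)'=-\mu_ju'\varphi_j$, we get $u'(y_1)\varphi_j'(y_1)-u'(0)\varphi_j'(0)\ge0$. But the left-hand side is negative.
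\end{proof}

\subsection{Main results}

\begin{theorem}\label{T1}
Let $(u,d)$ be a stream of $\mathrm P(\omega)$ such that $u'$ has a zero in $[0,d)$. Let $0<\gamma<1/2$ and $r>0$.

(i) There is $\tilde\omega\in C^3(\RR)$ with $\|\tilde\omega-\omega\|_{C^\gamma(J)}<r$ such that $\mathrm P(\tilde\omega)$, with the same $m$ and $Q$, has a non-symmetric solitary wave at distance less than $r$ from the stream. Its depth at infinity is $d$.

(ii) For every $\Lambda>0$ there is such an $\tilde\omega$ for which $\mathrm P(\tilde\omega)$ has a non-symmetric wave of least period $\Lambda$ at distance less than $r$ from the stream.

(iii) In both cases $\tilde\omega\in C^\infty$ if $\omega\in C^\infty$. If $m$ and $Q$ are allowed to change by less than $r$, then $\tilde\omega$ can be chosen to be a polynomial.
\end{theorem}

If $u'$ has no zero in $[0,d]$, then nearby flows are unidirectional, and their solitary waves are symmetric by \cite{KLW}. So the hypothesis on $u'$ is necessary and sufficient for (i). The next theorem shows that the exponent $1/2$ in (i) cannot be increased for any stream.

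\begin{theorem}\label{T2}
Let $(u,d)$ be any stream of $\mathrm P(\omega)$ and let $1/2<\gamma<1$. There is $r>0$ with the following property. If $\tilde\omega\in C^3(\RR)$ and $\|\tilde\omega-\omega\|_{C^\gamma(J)}<r$, then every solitary wave of $\mathrm P(\tilde\omega)$ at distance less than $r$ from the stream is symmetric. If zero is not an eigenvalue of \eqref{SL}, then there are no such waves at all.
\end{theorem}

In particular, one cannot take $\tilde\omega=\omega$ in Theorem \ref{T1}(i) when $r$ is small. We do not settle the endpoint $\gamma=1/2$, and we claim no sharpness for periodic waves.

\section{Reduction to a finite dimensional system}

In this section the stream satisfies \eqref{C}, and we treat two cases together. In the \emph{solitary case} we assume that $\mu_{N+1}>0$. In the \emph{periodic case} $x\in\RR/\Lambda\mathbb Z$, and we assume that
\begin{equation}\label{nonres}
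\mu_j\ne-(2\pi i/\Lambda)^2\qquad\text{for all integers }j\ge1,\ i\ge0.
\end{equation}

\subsection{Linearization}

The operator $\mathcal A$ has the Green function
\[
G(x-x';z,z')=\sum_{j\ge1}E_j(x-x')\varphi_j(z)\varphi_j(z'),\qquad -E_j''+\mu_jE_j=\delta_0 .
\]
In the periodic case $E_j$ is the periodic solution. In the solitary case we take
\begin{equation}\label{Ej}
E_j(x)=-\frac{\sin\xi_j|x|}{2\xi_j}\quad(j\le N),\qquad
E_j(x)=\frac{e^{-\sqrt{\mu_j}|x|}}{2\sqrt{\mu_j}}\quad(j>N).
\end{equation}
The function $G$ is even in $x-x'$ and symmetric in $z,z'$. We write $G*F$ for the integral operator with this kernel. Put $\Gamma(x)=-\frac1{2\pi}\log|x|$. By interior $W^{2,p}$ estimates, $G-\Gamma(|(x-x',z-z')|)$ is of class $C^1$ near an interior pole. The even function
\[
K(x)=G(x;y_0,y_0)
\]
is real-analytic for $x\ne0$.

In the solitary case we fix $0<\beta<\sqrt{\mu_{N+1}}$ and denote by $C^{i,1/2}_\beta$ the H\"older spaces with weight $\cosh\beta x$. Put $\mathcal Y=C_\beta^{0,1/2}(\overline S)\times C_\beta^{1,1/2}(\RR)$. Let $\Phi_1,\dots,\Phi_{2N}$ be the functions $\varphi_l(z)\cos\xi_lx$ and $\varphi_l(z)\sin\xi_lx$, and define
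\[
\ell_\nu(F_1,F_2)=\iint_SF_1\Phi_\nu\,dx\,dz+\int_\RR F_2\Phi_\nu(x,d)\,dx .
\]
We identify $F$ with $(F,0)$ and choose $\chi_\nu\in C_c^\infty(S)$ biorthogonal to the $\ell_\nu$. By separation of variables and Schauder estimates, the equation
\begin{equation}\label{T}
\mathcal Aw=F-\sum_\nu\ell_\nu(F)\chi_\nu
\end{equation}
has a bounded solution operator $T:\mathcal Y\to C^{2,1/2}_\beta(\overline S)$. If $F$ has compact support in $S$, then
\begin{equation}\label{TG}
TF=G*F-\sum_\nu\ell_\nu(F)\,G*\chi_\nu ,
\end{equation}
and this formula also defines $T$ on measures. In the periodic case we use periodic functions without weight, omit all $\ell_\nu$ and $\chi_\nu$, and put $T=\mathcal A^{-1}$.

Let $\mathcal X=C_\beta^{0,1/2}(\overline S)\cap C_\beta^{2,1/2}(\{d_0\le z\le d\})$. Since $\omega\in C^3$ and $\mathcal N$ contains no derivatives for $z\le d_1$, we have
\begin{equation}\label{N}
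\|\mathcal N(w_1)-\mathcal N(w_2)\|_{\mathcal Y}\le C\big(\|w_1\|_{\mathcal X}+\|w_2\|_{\mathcal X}\big)\|w_1-w_2\|_{\mathcal X}
\end{equation}
near the origin of $\mathcal X$.

\subsection{Reduction theorem}

Let $\lambda=(M_1,\dots,M_n,x_1,\dots,x_n)$ be the strengths and the distinct positions of $n$ vortices on the line $z=y_0$. The reduced system is
\begin{align}
&\sum_{j\ne i}M_jK'(x_i-x_j)=0,\qquad i=1,\dots,n-1,\label{R1}\\
&\sum_jM_je^{\mathrm i\xi_lx_j}=0,\qquad l=1,\dots,N,\label{R2}
\end{align}
where \eqref{R2} is omitted in the periodic case. Equations \eqref{R1} say that the vortices induce no vertical velocity on one another, and \eqref{R2} says that they leave no oscillating tails. We call a solution \emph{regular} if $n\ge3$, the $M_j$ are positive and pairwise distinct, and the differential of the system, viewed as a real system in $\lambda$, is surjective.

\begin{theorem}\label{T3}
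Suppose that the reduced system has a regular solution $\lambda^0$. Then assertion (i) of Theorem \ref{T1} holds in the solitary case, and assertion (ii) holds for the given $\Lambda$ in the periodic case. Assertion (iii) holds in both cases.
\end{theorem}

The rest of the section is devoted to the proof.

\subsection{A single vortex}

Fix an even function $f\in C_c^\infty(-1,1)$ which is constant near $0$, non-increasing on $(0,1)$, and has integral $1$. Put $V=\Gamma*f$. On odd functions, convolution with $\Gamma$ acts through the kernel
\begin{equation}\label{pos}
\Gamma(x-x')-\Gamma(x+x')>0,\qquad x,x'>0.
\end{equation}
Hence $V'=\Gamma*f'<0$ on $(0,\infty)$, and $\int f'V'>0$. Let $L^2_0$ consist of the functions in $L^2(-2,2)$ with mean zero, extended by zero. For these, $\sup_\RR|\Gamma*\phi|\le C\|\phi\|_{L^2}$.

\begin{lemma}\label{L2}
There exist $V_0>V(2)$, functions $g_0,\dots,g_q\in C_c^\infty(\RR)$ vanishing on $(-\infty,V_0]$, and a closed subspace $\mathcal Z\subset L^2_0\times\RR^q\times\RR$ with the following property. If $g^c=g_0+\sum_{i=1}^qc^{(i)}g_i$ for $c\in\RR^q$, then the smooth map
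\[
\mathcal M(\phi,c,\theta)=f+\phi-\int_\RR g^c(V+\Gamma*\phi-t^2)\,dt-\theta f',\qquad
\mathcal M:\mathcal Z\to L^2(-2,2),
\]
vanishes at the origin and has an invertible differential there.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the space of even functions in $C_c^\infty(-2,2)$ that are constant near $0$. Every $f_i\in\mathcal E$ equals $F_i(V)$, where $F_i$ is smooth on $\RR$ and vanishes near $(-\infty,V(2)]$. Put $g_i(v)=\frac1\pi\int F_i'(v-t^2)\,dt$. Integration in polar coordinates gives $\int g_i(v-t^2)\,dt=F_i(v)$. Cutting $g_i$ off above $V(0)+1$ preserves this identity for $v\le V(0)+1$. We take $f_0=f$. Then $\mathcal M(0)=0$, and the differential is
\begin{equation}\label{dM}
(\phi,c,\theta)\mapsto\phi-F_0'(V)\,\Gamma*\phi-\sum_ic^{(i)}f_i-\theta f',
\end{equation}
where $F_0'(V)=f'/V'\ge0$.

The terms containing $\phi$ define a Fredholm operator on $L_0^2$. Let $y\in L^2(-2,2)$ be orthogonal to its range, to $\mathcal E$ and to $f'$. Then $y$ is odd and $y-\Gamma*(F_0'(V)y)$ is constant, hence zero. In particular $y$ is continuous. The function $V'$ solves the same equation. Choose a number $t$ so that the maximum of $y+tV'$ over the compact set $(0,1)\cap\operatorname{supp}f'$ is zero. Evaluating the equation for $y+tV'$ at a maximum point and using \eqref{pos}, we find $F_0'(V)(y+tV')=0$, and so $y=-tV'$. Orthogonality to $f'$ gives $y=0$.

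Thus finitely many $f_i\in\mathcal E$ make \eqref{dM} surjective. We let $\mathcal Z$ be the orthogonal complement of its kernel.
\end{proof}

\subsection{A fixed point problem}

Let $\lambda$ range over a small closed ball centred at $\lambda^0$. Fix disjoint compact intervals $I_j$ containing $x_j$ in their interiors for all these $\lambda$, and let $I$ be their union. In the periodic case we take $I$ inside one open period. For a function $\rho$ on $I$ put
\[
T_0\rho=T(\rho\otimes\delta_{y_0}),\qquad \mathcal K\rho=(T_0\rho)|_{z=y_0}.
\]
By \eqref{TG}, the kernel of $\mathcal K$ is $\mathcal K(x,x')=\Gamma(x-x')+H(x,x')$ with $H\in C^1(I\times I)$.

We use two parameters. First $L$ is taken large, and then $\ep$ is taken small depending on $L$. The symbol $o(1)$ refers to this limit and is uniform in $\lambda$. Constants $C$ do not depend on $L$, $\ep$ or $\lambda$. Put
\begin{gather*}
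\delta_j=e^{-2\pi L/M_j^2},\qquad \zeta_j=\frac{x-x_j}{\delta_j},\\
h_j=\frac L{M_j}+M_jH(x_j,x_j)+\sum_{i\ne j}M_i\mathcal K(x_j,x_i).
\end{gather*}
For $c_1,\dots,c_n\in\RR^q$ we define
\[
\hat g_j(v)=\frac{\sqrt{M_j}}{\delta_j}\,g^{c_j}\Big(\frac{v-h_j}{M_j}\Big),\qquad g=\sum_j\hat g_j,
\]
and
\begin{equation}\label{om}
\tilde\omega(p)=\omega(p)+\alpha\ep\,g\Big(\frac{p-u_0}{\alpha\ep^2}\Big).
\end{equation}
The $j$th vortex will have width $\delta_j$ and will use the values of $g$ near $h_j$. Weaker vortices are thus narrower and use higher levels. This ordering lets one function $g$ serve all of them. Note that $g=0$ on $(-\infty,L/C]$.

We write $w=\alpha\ep^2v$ and $z=y_0+\ep t$, and put $R_j=I_j\times[-L,L]$ and $R=\bigcup R_j$ in the variables $(x,t)$. On $R$,
\[
\frac{\psi-u_0}{\alpha\ep^2}=v-B_\ep(t),\qquad B_\ep(t)=\frac{u_0-u(y_0+\ep t)}{\alpha\ep^2}=t^2+O(\ep|t|^3).
\]

\emph{The wave produced by a given source.} For $s\in L^\infty(R)$ let $s^\ep(x,z)=\ep^{-1}s(x,t)$ and $\bar s(x)=\int s\,dt$. Fix $L$ and a bounded set of such $s$. The function $T\delta_{(x',z')}$ is a cut-off logarithm plus a remainder depending continuously on $(x',z')$ in $\mathcal X$. The logarithmic potential of a bounded density on a horizontal segment is locally bounded in $C^{0,3/4}$, so its vertical translates are uniformly continuous in $C^{0,1/2}$. Hence the operators $s\mapsto Ts^\ep$ converge in norm to $s\mapsto T_0\bar s$, as maps $L^\infty(R)\to\mathcal X$, when $\ep\to0$.

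By \eqref{N}, the equation
\begin{equation}\label{outer}
v=Ts^\ep+(\alpha\ep^2)^{-1}T\mathcal N(\alpha\ep^2v)
\end{equation}
has a unique solution $v=\mathcal V(s)\in\mathcal X$ near $Ts^\ep$. The last term and its Lipschitz constant in $s$ are $O(\ep^2)$ in $C_\beta^{2,1/2}(\overline S)$. Consequently
\begin{equation}\label{conv}
\mathcal V(s)-T_0\bar s\to0\ \text{ in }\mathcal X,\qquad
\mathcal V(s)|_R-\mathcal K\bar s\to0\ \text{ in }C(R)
\end{equation}
as $\ep\to0$, uniformly in $s$ and together with the Lipschitz constants.

\emph{The source.} Our unknowns are $Z_j=(\phi_j,c_j,\theta_j)\in\mathcal Z$ with $\|Z_j\|\le r_0$ and $\hat v\in C(R)$ with $\|\hat v\|\le1$. Here $r_0$ is a small constant. Define
\begin{gather*}
\rho=\sum_j\frac{M_j}{\delta_j}(f+\phi_j)(\zeta_j),\qquad \sv=\mathcal K\rho+\frac{\hat v}L,\\
s=g(\sv-B_\ep)+\sum_j\theta_j\frac{M_j}{\delta_j}f'(\zeta_j)f(t).
\end{gather*}
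On $R_j$ we split $s=s_j+\check s$, where $\check s=\sum_{i\ne j}\hat g_i(\sv-B_\ep)$, and we extend $s_j$ by zero. We solve the system
\begin{align}
&(f+\phi_j)(\zeta_j)=\frac{\delta_j}{M_j}\,\bar s_j\quad\text{for }|\zeta_j|<2,\quad j=1,\dots,n,\label{F1}\\
&\hat v=L\Big(\mathcal V(s)|_R-\mathcal K\sum_j\bar s_j\Big).\label{F2}
\end{align}

\begin{lemma}\label{L3}
System \eqref{F1}, \eqref{F2} has a solution of size $o(1)$ depending continuously on $\lambda$. It satisfies $\sv=\mathcal V(s)|_R$. The part of $s^\ep$ in $R_j$ has $L^1$ norm at most $C$ and integral $M_j+o(1)$, and its support shrinks to $(x_j,y_0)$.
\end{lemma}

\begin{proof}
Since $M_j\Gamma(\delta_j)=L/M_j$ and the $\phi_i$ have mean zero, we have on $R_j$
\begin{equation}\label{inner}
\frac{\sv-h_j}{M_j}=V(\zeta_j)+(\Gamma*\phi_j)(\zeta_j)+O\big(|x-x_j|+L^{-1}\big).
\end{equation}
The remainder is affine in the unknowns, and its linear part has norm $O(L^{-1})$. If $r_0$ is small, then \eqref{inner} is less than $V_0$ for $|\zeta_j|\ge2$. Indeed, it is at most $V(2)+Cr_0+o(1)$ for $2\le|\zeta_j|\le L$, and at most $V(L)+C$ for $|\zeta_j|\ge L$. Thus $s_j$ is supported in $|\zeta_j|\le2$, $|t|\le C$. After the substitution $t\mapsto\sqrt{M_j}\,t$, equation \eqref{F1} reads $\mathcal M(Z_j)=o(1)$, where the right-hand side also has Lipschitz constant $o(1)$.

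Next we estimate $\check s$. By \eqref{inner},
\[
\sv\le\min\{L/M_j,\ M_j\Gamma(x-x_j)\}+C\quad\text{on }R_j,
\]
whereas $\hat g_i(\sv-B_\ep)\ne0$ requires $\sv\ge L/M_i-C$. The strengths are distinct, so for $i\ne j$ this can happen on $R_j$ only if $M_j<M_i$ and
\[
|x-x_j|\le Ce^{-2\pi L/(M_iM_j)}\le C\delta_ie^{-L/C}.
\]
Since $|\hat g_i|+|\hat g_i'|\le C/\delta_i$, both $\|\check s\|_{L^1}$ and $\sup|\mathcal K\int\check s\,dt|$ are $O(L^2e^{-L/C})$. The Lipschitz constant of $\mathcal K\int\check s\,dt$ obeys the same bound. The right-hand side of \eqref{F2} equals
\[
L\,\mathcal K\!\int\check s\,dt+L\big(\mathcal V(s)|_R-\mathcal K\bar s\big).
\]
By \eqref{conv}, it is $o(1)$ together with its Lipschitz constant.

Applying $\mathcal M'(0)^{-1}$ to \eqref{F1}, we obtain a uniform contraction for small $r_0$. For fixed values of the unknowns it is continuous in $\lambda$. Hence its fixed point is $o(1)$ and is continuous in $\lambda$. At the fixed point $\rho=\sum\bar s_j$, so \eqref{F2} gives $\sv=\mathcal V(s)|_R$. The assertions about $s^\ep$ follow from \eqref{F1} and the bounds above.
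\end{proof}

\subsection{Proof of Theorem \ref{T3}}

Let $v=\mathcal V(s)$ be given by Lemma \ref{L3}, and let $(\psi,\eta)$ correspond to $w=\alpha\ep^2v$.

\emph{The vorticity is unchanged outside $R$.} We have $v=T_0\bar s+o(1)$, $\|\bar s\|_{L^1}\le C$ and $\|\bar s\|_{L^\infty}\le e^{CL}$. Hence $|v|\le CL$ everywhere, and $|v|\le C$ outside fixed small neighbourhoods of the points $(x_j,y_0)$. Inside these neighbourhoods, $B_\ep(t)\ge L^2/8$ for $|t|\ge L/2$. Recall that $u\le u_0$ and that $g=0$ on $(-\infty,L/C]$. It follows that $\tilde\omega(\psi)=\omega(\psi)$ outside $R$ and that $s$ vanishes near $\partial R$.

Therefore $\|s^\ep\|_{C^{0,1/2}}\le C_L\ep^{-3/2}$, where $C_L$ depends on $L$. From \eqref{outer} and \eqref{om} we get
\begin{equation}\label{small}
\|w\|_{C_\beta^{2,1/2}(\overline S)}\le C_L\ep^{1/2},\qquad
\|\tilde\omega-\omega\|_{C^\gamma}\le C_L\ep^{1-2\gamma}.
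\end{equation}
By \eqref{flat} and \eqref{T}, the pair $(\psi,\eta)$ solves $\mathrm P(\tilde\omega)$ if all $\theta_j$ and all the numbers
\[
\hat\ell_\nu=\ell_\nu\big(s^\ep+(\alpha\ep^2)^{-1}\mathcal N(w)\big)
\]
are zero.

\emph{The choice of $\lambda$.} Put $\mathcal F_j=\iint_{R_j}s\,\sv_x\,dx\,dt$. The term $g(\sv-B_\ep)\sv_x$ is the $x$-derivative of a function vanishing at both ends of $I_j$, so it does not contribute. Integrating the other term by parts and using \eqref{inner}, we find
\begin{equation}\label{Fth}
\mathcal F_j=\theta_j\frac{M_j^2}{\delta_j}\Big(\int f'V'+o(1)\Big).
\end{equation}
The same computation shows that $\mathcal F_j$ is continuous in $\lambda$.

We now compute $\mathcal F_i$ from \eqref{outer} and \eqref{TG}. The interaction of the source in $R_i$ with itself is exactly zero, because the locally integrable kernel $G_x$ changes sign when its two points are interchanged. All other kernels are continuous on the relevant supports. Thus Lemma \ref{L3} gives, uniformly in $\lambda$,
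\begin{gather*}
\hat\ell_\nu\to\ell^0_\nu:=\sum_jM_j\Phi_\nu(x_j,y_0),\\
\mathcal F_i\to M_i\Big[\sum_{j\ne i}M_jK'(x_i-x_j)-\sum_\nu\ell_\nu^0\,(G*\chi_\nu)_x(x_i,y_0)\Big].
\end{gather*}
By Lemma \ref{L1}, the limits of the $\hat\ell_\nu$ and of $\mathcal F_1,\dots,\mathcal F_{n-1}$ are obtained from the left-hand sides of \eqref{R1}, \eqref{R2} by an invertible matrix of class $C^1$. So the limit map vanishes at $\lambda^0$, and its restriction to a suitable affine subspace is a local diffeomorphism there. By Brouwer's degree there is $\lambda=\lambda^0+o(1)$ for which all $\hat\ell_\nu$ and $\mathcal F_1,\dots,\mathcal F_{n-1}$ vanish.

For this $\lambda$ we have $\Delta\psi+\omega(\psi)+\alpha\ep^2s^\ep=0$, together with \eqref{kin} and \eqref{bern}. Integration of \eqref{ff} over the line, or over a period, gives $\sum_j\mathcal F_j=0$. Hence $\mathcal F_n=0$ too, and all $\theta_j$ vanish by \eqref{Fth}. We have obtained a solution of $\mathrm P(\tilde\omega)$, which by \eqref{small} is as close to the stream as required.

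\emph{Absence of symmetry.} The function $-k(\eta-d)/(\alpha\ep^2)=v(\cdot,d)$ converges to $v_*(\cdot,d)$, where
\[
v_*(x,z)=\sum_jM_j^0\,G(x-x_j^0;z,y_0).
\]
The convergence is uniform, with uniform exponential decay in the solitary case. Away from its poles $v_*$ solves $\mathcal Av_*=0$. By unique continuation, a solution of this equation with isolated poles is determined by its trace on $z=d$, since the boundary condition supplies the remaining Cauchy datum. In particular $v_*(\cdot,d)\not\equiv0$.

Suppose that $\eta$ is symmetric along a sequence $L\to\infty$. The axes remain bounded, so $v_*(\cdot,d)$ is invariant under a reflection in $x$. Then so is $v_*$. The strengths of the poles are distinct, hence the reflection fixes every $x_j^0$. This is impossible, since a reflection of the line or of the circle has at most two fixed points and $n\ge3$.

In the periodic case, a function with least period smaller than $\Lambda$ has a period in $[\Lambda/3,2\Lambda/3]$. The same argument, applied to translations, excludes this.

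\emph{Assertion (iii).} The difference $\tilde\omega-\omega$ in \eqref{om} is smooth. To obtain a polynomial, fix $L$ and $\ep$. The function $\tilde\omega\in C^3(J)$ is continuous in $\lambda$ and affine in $c=(c_1,\dots,c_n)$. Write its Bernstein polynomial on $J$ as $\tilde\omega+\varrho$. As the degree grows, $\varrho$ and $\partial_c\varrho$ tend to zero in $C^3(J)$, uniformly in $(\lambda,c)$.

Let $u_\varrho$ solve $u''+(\omega+\varrho)(u)=0$ with the Cauchy data of $u$ at $0$. Take $m$ and $Q$ from the stream $(u_\varrho,d)$, and replace $u$ by $u_\varrho$ in \eqref{cv} and in $B_\ep$. Keep $a$, $b$, $u_0$, $\alpha$ and $\mathcal A$ unchanged. Then $\mathcal N$ changes by a map into $\mathcal Y$ which vanishes at $w=0$ and whose Lipschitz constant in $(w,c)$ tends to zero. The change of $B_\ep$ tends to zero with its $c$-derivatives. Hence the contraction persists, and its fixed point, the $\hat\ell_\nu$ and the $\mathcal F_j$ change arbitrarily little, uniformly in $\lambda$. The support properties and the degree are preserved, and \eqref{ff} applies to $\omega+\varrho$. We obtain a solution for the polynomial $\tilde\omega+\varrho$, to which the proof of non-symmetry applies as before. \qed

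\section{Non-symmetric steady waves}

In this section we prove Theorem \ref{T1} by finding regular solutions of the reduced system for streams close to the given one.

\subsection{Deformation of the stream}

The problem is unchanged when $(\psi,\omega(p),m)$ is replaced by $(-\psi,-\omega(-p),-m)$. We allow this replacement in the following lemma.

\begin{lemma}\label{L4}
Under the assumptions of Theorem \ref{T1}, every neighbourhood of $(\omega,u)$ in $C^\gamma(J)\times C^2$ contains a family $(\omega^\tau,u^\tau)$, with $\tau$ near some $\tau_*$, which has the following properties. The pair $(u^\tau,d)$ is a stream of $\mathrm P(\omega^\tau)$ with the given $m$ and $Q$, and it satisfies \eqref{C} with $y_0$ independent of $\tau$. The function $\omega^\tau$ is as smooth as $\omega$. Problem \eqref{SL} depends smoothly on $\tau$, zero is an eigenvalue for $\tau=\tau_*$, and $\partial_\tau\mu_j>0$ whenever $\mu_j\le0$.
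\end{lemma}

\begin{proof}
Recall that $u'^2=U(u)$. If $\Theta$ is a diffeomorphism of $\RR$, then $\tilde u(z)=\Theta(u(Bz+z_0))$ solves $\tilde u''+\tilde\omega(\tilde u)=0$ with
\begin{equation}\label{Th}
\tilde\omega\circ\Theta=B^2(\Theta'\omega-\Theta''U).
\end{equation}
Suppose first that $u'(0)=0$. Then $m\ne0$, since $U(m)\ne U(0)$. Take a small $z_0<0$, $B=1-z_0/d$, and $\Theta$ smoothly close to the identity with $\Theta(u(z_0))=0$, $\Theta(m)=m$ and $\Theta'(m)=1/B$. The new stream has the same $d$, $m$ and $Q$, while $\tilde u'(0)\ne0$ and $\tilde u'(-z_0/B)=0$. Changing the sign if necessary, we may therefore assume \eqref{C}.

Now let $B=1$ and $z_0=0$. Fix a non-zero $\chi\in C_c^\infty(1,2)$ with $\chi\ge0$. For small $h>0$ and bounded $\tau$ define $\Theta$ by
\[
\Theta(0)=0,\qquad\Theta'(p)=1+\tau\sqrt h\,\chi\Big(\frac{u_0-p}h\Big),
\]
and put $(\omega^\tau,u^\tau)=(\tilde\omega,\tilde u)$. Nothing changes near $z=0$ and $z=d$. Since $U=O(h)$ on the support of $\Theta''$, formula \eqref{Th} shows that $\tilde\omega-\omega$ is $O(h^{1/2})$ in $C(J)$ and $O(h^{-1/2})$ in $C^1(J)$. Hence it is $O(h^{1/2-\gamma})$ in $C^\gamma(J)$. Also $\tilde u-u=O(h^{1/2})$ in $C^2$.

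Let $\varphi''+\omega'(u)\varphi=0$, $\varphi(0)=0$ and $u'\varphi'-u''\varphi=1$. With $\vartheta=\Theta'(u)$, the corresponding function for the new stream is
\[
\tilde\varphi=\vartheta\varphi+\tilde u'\int_0^z\frac{\vartheta^{-2}-1}{u'^2}\,dz,
\]
as one checks from $(\tilde\varphi/\tilde u')'=\tilde u'^{-2}$. The integrand vanishes near the zeros of $u'$. Since $u''(d)-\kappa k=-1/k$, we obtain
\[
\tilde\varphi'(d)-\kappa\tilde\varphi(d)=\varphi'(d)-\kappa\varphi(d)-\frac1k\int_0^d\frac{\vartheta^{-2}-1}{u'^2}\,dz .
\]
Rescaling $z$ by $\sqrt h$ near each maximum of $u$ shows that the last integral tends to $-C_0\tau$ as $h\to0$, with $C_0>0$. So the left-hand side vanishes at some $\tau_*$ which stays bounded as $h\to0$. For this value zero is an eigenvalue.

Finally, let $\varpi=\partial_\tau\log\vartheta\ge0$. From $\tilde\omega'(\tilde u)=-\tilde u'''/\tilde u'$ we get $\partial_\tau[\tilde\omega'(\tilde u)]=-(\tilde u'^2\varpi')'/\tilde u'^2$. Write $\varphi_j=\tilde u'\phi$ near the support of $\varpi$, so that $(\tilde u'^2\phi')'=-\mu_j\tilde u'^2\phi$. Then
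\[
\partial_\tau\mu_j=\int(\tilde u'^2\varpi')'\phi^2\,dz=2\int\varpi\,\tilde u'^2(\phi'^2-\mu_j\phi^2)\,dz .
\]
This is positive if $\mu_j<0$. It is also positive if $\mu_j=0$, since $\tilde u'^2\phi'$ is then the non-zero constant $\tilde u'(0)\varphi_j'(0)$.
\end{proof}

\subsection{Periodic waves}

\begin{proof}[Proof of Theorem \ref{T1}(ii)]
By the monotonicity in Lemma \ref{L4}, we can choose $\tau$ so that \eqref{nonres} holds. Take $n=3$ and put $r_1=x_2-x_3$, $r_2=x_3-x_1$, $r_3=x_1-x_2$. Since $K'$ is odd, the strengths $M_j=K'(r_j)$ solve \eqref{R1}. If they are non-zero, then the differential with respect to $M$ has rank two.

We need three points of the open set $\mathcal O=\{x\ne0:K'(x)>0\}$ whose sum is zero in $\RR/\Lambda\mathbb Z$. The function $K'$ is analytic and non-constant on $(0,\Lambda)$, so $-\mathcal O$ is the complement of $\mathcal O$ up to a null set. Suppose there is no such triple. Then for each $r_3\in\mathcal O$ the set $\mathcal O+r_3$ is disjoint from $-\mathcal O$, and hence equals $\mathcal O$ up to a null set. The translations with this property form a group containing an open set, that is, the whole circle. This contradicts $|\mathcal O|=\Lambda/2$.

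Any two of the $r_j$ can be varied independently, so a small perturbation makes the $M_j$ distinct. Theorem \ref{T3} now applies, and it also gives (iii) for periodic waves.
\end{proof}

\subsection{A limit system}

For solitary waves we take $\mu_{N+1}$ small and place the vortices at distances of order $\mu_{N+1}^{-1/2}$. Each position then splits into a slow variable $t_j$ and a phase $s_j$, and we are led to the following system.

Let $N\ge1$, let $\xi_1,\dots,\xi_N$ be distinct positive numbers, and let $W_l>0$ and $W=\sum W_l$. We identify $\mathbb C^N$ with $\RR^{2N}$, with real scalar product $\langle\cdot,\cdot\rangle$, and put
\[
\bfe(s)=\big(\sqrt{W_l}\,e^{\mathrm i\xi_ls}\big)_{l=1}^N,\qquad
D(t,s)=\sgn(t)\Big[e^{-|t|}+\sum_lW_l\cos\xi_ls\Big],
\]
where $\sgn0=0$.

\begin{lemma}\label{L5}
There exist $n\ge3$, real numbers $t_1<\dots<t_n$ and $s_1,\dots,s_n$, and distinct positive $M_1,\dots,M_n$ such that
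\begin{equation}\label{lim}
\sum_jM_jD(t_i-t_j,s_i-s_j)=0\quad(1\le i<n),\qquad\sum_jM_j\bfe(s_j)=0,
\end{equation}
and the differential of \eqref{lim} with respect to $(M,s)$ is surjective.
\end{lemma}

\begin{proof}
Put $E(t,s)=\sum_jM_jD(t-t_j,s-s_j)$ and
\[
\ba_j=\sum_{i\le j}M_i\bfe(s_i),\qquad p_j=\langle\bfe(s_j),\ba_j+\ba_{j-1}\rangle .
\]

\emph{Step 1: finding the $t_j$.} Suppose that $M_j\ge0$ and $s_j$ satisfy
\begin{equation}\label{crit}
\ba_n=0,\qquad\ba_j\ne0\quad\text{and}\quad p_j-M_j<p_{j+1}+M_{j+1}\quad(1\le j<n).
\end{equation}
We claim that there are $t_1<\dots<t_n$, with differences depending continuously on $(M,s)$, such that $E(t_j,s_j)=0$ for all $j$.

We build a positive function $A(t)$. On $(t_j,t_{j+1})$ let $A$ be a translate of $2|\ba_j|\cosh t$, on an interval where its derivative increases from $p_j-M_j$ to $p_{j+1}+M_{j+1}$. This determines $t_{j+1}-t_j>0$. Put $A=(1+W)M_1e^{t-t_1}$ for $t<t_1$ and $A=(1+W)M_ne^{t_n-t}$ for $t>t_n$. Since $p_1=WM_1$ and $p_n=-WM_n$, we have $A'(t_j\pm0)=p_j\mp M_j$ for every $j$. The quantity $A^2-A'^2$ jumps at $t_j$ by
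\[
4|\ba_j|^2-4|\ba_{j-1}|^2=4M_jp_j,
\]
while $A'^2$ jumps by $-4M_jp_j$. So $A$ is continuous and $-A''+A=2\sum M_j\delta_{t_j}$, which gives $A=\sum M_je^{-|t-t_j|}$. Using $\ba_n=0$, we get
\[
E(t_j,s_j)=-\tfrac12\big(A'(t_j+0)+A'(t_j-0)\big)+p_j=0,
\]
as claimed. Similarly,
\begin{equation}\label{gap}
E(t,s)=-A'(t)+2\langle\ba_j,\bfe(s)\rangle\qquad\text{for }t_j<t<t_{j+1}.
\end{equation}

\emph{Step 2: a solution with positive strengths.} Fix $h>0$ with $h\xi_l<\pi$ for all $l$. Put $s_j=jh$ and $P_l(z)=1-2z\cos(h\xi_l)+z^2$. For an odd integer $\nu$ let $n=\nu+2N+1$, and define the $M_j$ by
\[
M(z):=\sum_{j=1}^nM_jz^{j-1}=(1+z)^\nu\prod_lP_l(z).
\]
Then $\ba_n=0$, because $M(e^{\mathrm ih\xi_l})=0$. Summation of geometric series gives
\begin{equation}\label{pgen}
\sum_{j=1}^np_jz^{j-1}=M(z)\sum_lW_l\frac{1-z^2}{P_l(z)} .
\end{equation}
Hence $M_{j+1}+M_j+p_{j+1}-p_j$ is the coefficient of $z^j$ in
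\begin{equation}\label{pol1}
(1+z)M(z)\Big[1+\sum_lW_l\frac{(1-z)^2}{P_l(z)}\Big].
\end{equation}
Also, the number $\sum_{i\le j}M_i\sin\big(h\xi_1(j-i+\frac12)\big)$ vanishes if $\ba_j=0$, and it is the coefficient of $z^{j-1}$ in
\begin{equation}\label{pol2}
\sin(h\xi_1/2)\,(1+z)M(z)/P_1(z).
\end{equation}

P\'olya's theorem \cite[Theorem 56]{HLP} implies the following: if a real polynomial $P$ is positive on $[0,\infty)$, then for all large $\nu$ every coefficient of $(1+z)^\nu P(z)$, up to its degree, is positive. It applies to $M(z)$, \eqref{pol1} and \eqref{pol2}, which have degrees $n-1$, $n$ and $n-2$. So for large $\nu$ all $M_j$ are positive and \eqref{crit} holds.

We have $M_{n+1-j}=M_j$ and, by \eqref{pgen}, $p_{n+1-j}=-p_j$. Hence $A'$ takes opposite values at the ends of the middle interval $\mathcal I=(t_{n/2},t_{n/2+1})$. We translate $t$ so that the zero of $A'$ in $\mathcal I$ is $t=0$. With $\ba=\ba_{n/2}$, formula \eqref{gap} becomes
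\[
E(t,s)=-2|\ba|\sinh t+2\langle\ba,\bfe(s)\rangle,\qquad t\in\mathcal I .
\]

\emph{Step 3: adding vortices of zero strength.} The function $\langle\ba,\bfe(s)\rangle$ is a non-trivial trigonometric sum with mean value zero, so it has a zero. Therefore the set $\{E=0,\ t\in\mathcal I\}$ contains an arc on which $E_s\ne0$. Along this arc $t$ is a strictly monotone function of $s$.

Any function of the form
\begin{equation}\label{span}
c_1\cosh t+c_2\sinh t+\langle\bc,\bfe(s)\rangle
\end{equation}
that vanishes on the arc is a multiple of $E$. Indeed, after subtracting such a multiple we have $c_2=0$. By analyticity,
\[
c_1\sqrt{1+\langle\ba,\bfe(s)\rangle^2/|\ba|^2}+\langle\bc,\bfe(s)\rangle=0\qquad\text{for all }s\in\RR .
\]
Taking the mean value gives $c_1=0$, and then $\bc=0$.

The functions \eqref{span} form a finite dimensional space. So there are finitely many points of the arc such that vanishing at these points already implies vanishing on the arc. We add them to the configuration with zero strengths and renumber. The function $E$ does not change. At a new point $p_j=2\langle\ba,\bfe(s_j)\rangle=A'(t_j)$, and $A'$ is increasing on $\mathcal I$. Thus \eqref{crit} still holds, and Step 1 returns the same $t_j$.

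\emph{Step 4: surjectivity.} Let $(y_1,\dots,y_{n-1},\bc)$ annihilate the range of the differential of \eqref{lim}, and put $y_n=0$. Variation of the phase $s_j$ of a new point gives $y_jE_s(t_j,s_j)=0$, so $y_j=0$ for the new points. Variation of the strengths shows that
\[
E^*(t,s)=\sum_iy_iD(t-t_i,s-s_i)-\langle\bc,\bfe(s)\rangle
\]
vanishes at every point $(t_j,s_j)$. For $t\in\mathcal I$ this function has the form \eqref{span}. By Step 3, it equals $\vartheta E$ there for some $\vartheta\in\RR$.

Let $t_j$ be an end of $\mathcal I$. The value of $E^*-\vartheta E$ at $(t_j,s_j)$ and its limit from $\mathcal I$ are both zero, and they differ by $\pm(1+W)(y_j-\vartheta M_j)$. Hence $y_j=\vartheta M_j$. Then $E^*-\vartheta E$ is analytic across $t=t_j$ and vanishes on the next interval too. Continuing in both directions, we get $y=\vartheta M$. As $y_n=0$ and $M_n>0$, we conclude that $\vartheta=0$, $y=0$ and $\bc=0$.

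\emph{Step 5: distinct strengths.} The $2N$ numbers $e^{\pm\mathrm ih\xi_l}$ are distinct, so the vectors $\bfe'(jh)$, $1\le j\le2N$, span $\RR^{2N}$. Hence any small change of the strengths can be compensated by a small change of the old phases so as to keep $\ba_n=0$. We make all strengths positive and distinct in this way. The other conditions in \eqref{crit} are open, so Step 1 supplies nearby $t_j$. Surjectivity is an open condition as well.
\end{proof}

\subsection{Solitary waves}

\begin{proof}[Proof of Theorem \ref{T1}(i)]
Take the family of Lemma \ref{L4}. Let $N$ and $\xi_l$ refer to $\tau=\tau_*$, where $\mu_{N+1}=0$, and put $W_l=\varphi_l(y_0)^2/\varphi_{N+1}(y_0)^2$ at this value. By Lemma \ref{L1}, $N\ge1$ and $0<W_l<\infty$. Let $M_j$, $s_j$, $t_j$ be given by Lemma \ref{L5}.

Let $\tau\downarrow\tau_*$. Then $\mu:=\mu_{N+1}(\tau)$ is positive and comparable to $\tau-\tau_*$, so $\xi_l(\tau)=\xi_l+O(\mu)$. The almost periods of $\bfe(s)$, to any given accuracy, are relatively dense in $\RR$. Hence we can choose $X_j=X_j(\tau)$ such that
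\[
\sqrt\mu\,X_j\to t_j,\qquad e^{\mathrm i\xi_lX_j}\to1\quad(l=1,\dots,N).
\]
Since $\mu X_j\to0$, we also have $e^{\mathrm i\xi_l(\tau)X_j}\to1$.

Put $x_j=X_j+s_j$ and regard $(M,s)$ as the variables. By \eqref{Ej},
\[
-2K'(x)=\sgn(x)\Big[\sum_{l\le N}\varphi_l(y_0)^2\cos\big(\xi_l(\tau)x\big)+\sum_{l>N}\varphi_l(y_0)^2e^{-\sqrt{\mu_l}|x|}\Big].
\]
For $i\ne j$ the distance $|x_i-x_j|$ tends to infinity, so the terms with $l>N+1$ disappear in the limit. Therefore
\[
-\frac{2K'(x_i-x_j)}{\varphi_{N+1}(y_0)^2}\to D(t_i-t_j,s_i-s_j),\qquad
e^{\mathrm i\xi_l(\tau)x_j}\to e^{\mathrm i\xi_ls_j},
\]
locally in $C^1$ with respect to $s$. Up to non-zero factors, system \eqref{R1}, \eqref{R2} thus converges in $C^1$ to \eqref{lim}. By Lemma \ref{L5} and the implicit function theorem, it has a regular solution for $\tau>\tau_*$ close to $\tau_*$. We fix such a $\tau$ and apply Theorem \ref{T3} to $(\omega^\tau,u^\tau)$. This proves (i) and the remaining part of (iii).
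\end{proof}

\section{Symmetry of solitary waves for $\gamma>1/2$}

In this section $(u,d)$ is an arbitrary stream, $1/2<\gamma<1$ and $\sigma=\tilde\omega-\omega$. We use the variables \eqref{cv} and assume that $\|\sigma\|_{C^\gamma(J)}\le r$ and $\|w\|_{C^2}\le r$, with $r$ small. Constants $C$ do not depend on $\sigma$ or $w$.

\subsection{The second variation}

The function $\sigma'$ may be large. The role of the exponent $1/2$ is that $\sigma'(\psi)$ is nevertheless small after integration across the stream.

\begin{lemma}\label{L6}
For $\psi=u+bw$ and all $x\in\RR$, $z_1\in[0,d]$, we have $\big|\int_0^{z_1}\sigma'(\psi)\,dz\big|\le Cr$.
\end{lemma}

\begin{proof}
Split $[0,d]$ into finitely many fixed intervals, on each of which $|\psi_z|\ge1/C$ or $|\psi_{zz}|\ge1/C$. On one of them let $z_*$ minimize $|\psi_z|$, and put $\sigma_*=\sigma(\psi)-\sigma(\psi(z_*))$. On either side of $z_*$,
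\[
\int\sigma'(\psi)\,dz=\Big[\frac{\sigma_*}{\psi_z}\Big]+\int\frac{\sigma_*\psi_{zz}}{\psi_z^2}\,dz .
\]
For an interval of the first kind this is $O(r)$. On an interval of the second kind, $|\psi_z|$ increases away from $z_*$ and $|\psi_z|\ge|z-z_*|/C$. Hence $|\psi-\psi(z_*)|\le C\psi_z^2$ and $|\sigma_*|\le Cr|\psi_z|^{2\gamma}$. The boundary terms are then $O(r)$. The integrand is at most $Cr|z-z_*|^{2\gamma-2}$, which is integrable because $\gamma>1/2$.
\end{proof}

Put $\mathcal J=1+(ab'-a'b)w$ and $\tilde\Omega(p)=\int_m^p\tilde\omega$. In the variables \eqref{cv} we have $Y_z=1-(aw)_z$, $\psi_Y=(u+bw)_z/Y_z$ and $\psi_X=\mathcal Jw_x/Y_z$. Thus
\[
\mathcal L(z,w,w_x,w_z)=\big(\tfrac12(\psi_X^2+\psi_Y^2)-\tilde\Omega(\psi)+Q-Y\big)Y_z
\]
is a first order Lagrangian. The first variation of $\iint\mathcal L$ in a direction $\phi$ is
\[
-\iint\big(\Delta\psi+\tilde\omega(\psi)\big)\mathcal J\phi\,dx\,dz+\frac1{2k}\int_{z=d}\big(|\nabla\psi|^2+2\eta-2Q\big)\phi\,dx ,
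\]
so solutions of $\mathrm P(\tilde\omega)$ are critical points. Let $\fh_w(v,\phi)$ be the second variation of $\int_0^d\mathcal L\,dz$ at $w$, and put
\[
\fh(v,\phi)=\int_0^dv_x\phi_x\,dz+\fb(v,\phi),\qquad\|v\|^2=\int_0^d|\nabla v|^2\,dz .
\]
All three are functions of $x$. When $\sigma=0$ and $w=0$ we have $\fh_w=\fh$. The contribution of $\sigma$ to $\fh_w$ is
\[
-\int_0^d\big[\sigma'(\psi)b\mathcal J+\sigma(\psi)(ab'-a'b)\big]v\phi\,dz .
\]
Integrating the first term by parts and using Lemma \ref{L6}, we obtain
\begin{equation}\label{hess}
|\fh_w(v,\phi)-\fh(v,\phi)|\le Cr\|v\|\,\|\phi\|.
\end{equation}
We apply this along the segment joining two solutions. Their difference $v$ then satisfies
\begin{equation}\label{diff}
\Big|\int\fh(v,\phi)\,dx\Big|\le Cr\int\|v\|\,\|\phi\|\,dx .
\end{equation}

\subsection{Proof of Theorem \ref{T2}}

Let $w$ be a solitary wave, let $w_\infty(z)$ be its limit, and put $v=w-w_\infty\not\equiv0$. Fix a small $\beta>0$, with $4\beta^2$ less than the smallest positive eigenvalue of \eqref{SL}.

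\emph{Step 1: a sign property.} Here we use the definiteness of the flow force on the oscillating modes, which was exploited in \cite{KL}. Write
\[
v=\sum_{\mu_j\le0}\alpha_j(x)\varphi_j+v_+ ,
\]
where $v_+$ is orthogonal to these $\varphi_j$. Let $\rho=e^{-2\beta|x-x_0|}$. The form $\fb$ is coercive on the positive modes. For small $\beta$, the choice $\phi=\rho v_+$ in \eqref{diff} therefore gives
\begin{equation}\label{plus}
\int\rho\|v_+\|^2dx\le Cr\int\rho\|v\|^2dx .
\end{equation}

By \eqref{ff}, the flow force
\[
\mathcal S=\int_0^d\mathcal L(z,w,0,w_z)\,dz-\frac12\int_0^d\frac{\mathcal J^2}{Y_z}w_x^2\,dz
\]
has the same value for $w$ and $w_\infty$. Moreover, $w_\infty$ is a critical point of the first integral. Taylor's formula and \eqref{hess} give $|\fb(v,v)-\int v_x^2\,dz|\le Cr\|v\|^2$. Together with \eqref{plus} this yields
\begin{equation}\label{cone}
\int\rho\Big[\|v_+\|^2+\sum_{\mu_j\le0}\big(\alpha_j'^2+|\mu_j|\alpha_j^2\big)\Big]dx\le Cr\int\rho\|v\|^2dx .
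\end{equation}
If zero is not an eigenvalue, then the left-hand side controls $\int\rho\|v\|^2dx$, and so $v=0$ for small $r$. This proves the last assertion of the theorem; the rate of decay was not used.

From now on $\mu_{N+1}=0$. If $\alpha_{N+1}(x_0)=0$, then integration by parts gives $\int\rho\,\alpha_{N+1}^2\le\beta^{-2}\int\rho\,\alpha_{N+1}'^2$, and \eqref{cone} again forces $v=0$. Hence $\alpha_{N+1}$ has a constant sign on $\RR$.

\emph{Step 2: asymptotics of differences.} Let $H_\nu$ be the space with norm $(\int e^{2\nu x}\|v\|^2dx)^{1/2}$. Suppose that $\nu>0$ and $\nu^2$ is not an eigenvalue. Then $|(\xi+\mathrm i\nu)^2+\mu_j|$ is comparable to $1+\xi^2+|\mu_j|$ for $\xi\in\RR$. By the Fourier transform, $\int\fh\,dx$ defines an isomorphism $H_\nu\to H_{-\nu}^*$. Taking $\nu=\beta$ in this statement and using \eqref{diff}, we see that for small $r$
\begin{equation}\label{uniq}
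\text{two solutions whose difference lies in $H_\beta$ coincide.}
\end{equation}

The form $\fh_{w_\infty}$ also admits separation of variables. It is the sum of $\int\mathcal J^2Y_z^{-1}v_x\phi_x\,dz$ and a form in $z$ alone. By \eqref{hess} and the min-max principle, its $(N+1)$th eigenvalue $\tilde\mu$ satisfies $|\tilde\mu|<\beta^2$, and no other eigenvalue lies in $[0,\beta^2]$. The corresponding eigenfunction $\tilde\varphi$ is close to $\varphi_{N+1}$ in $L^2$.

Let $\hat v\ne0$ be the difference of two solutions converging to $w_\infty$ in $C^1$ at the rate $e^{-\nu_0|x|}$. Since $\tilde\omega\in C^3$,
\[
\Big|\int\fh_{w_\infty}(\hat v,\phi)\,dx\Big|\le\tilde C\int e^{-\nu_0|x|}\|\hat v\|\,\|\phi\|\,dx,
\]
where $\tilde C$ may depend on $\tilde\omega$ and on the solutions. If $\hat v\in H_\nu$, this functional of $\phi$ belongs to $H^*_{-\nu'}$ for $\nu\le\nu'\le\nu+\nu_0$. Take $0<\nu<\nu'\le\beta$ in this range, with $\nu^2$ and $\nu'^2$ different from $\tilde\mu$, and shift the contour in the Fourier transform. We find that $\hat v\in H_{\nu'}$, unless $\nu^2<\tilde\mu<\nu'^2$ and the pole contributes a non-zero multiple of $e^{-\sqrt{\tilde\mu}x}\tilde\varphi$.

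We start from a small $\nu>0$ and iterate. By \eqref{uniq}, the iteration cannot reach $\nu'=\beta$. Therefore $\tilde\mu>0$ and
\begin{equation}\label{asy}
\hat v-c(\hat v)\,e^{-\sqrt{\tilde\mu}x}\tilde\varphi\in H_{\nu'}\quad\text{for some }\nu'>\sqrt{\tilde\mu}\text{ and }c(\hat v)\ne0 .
\end{equation}

\emph{Step 3: reflection.} We apply \eqref{asy} to $v(x,z)$ and to $v(-x,z)$. Both coefficients have the sign of $\alpha_{N+1}$, which is constant by Step 1. A translation in $x$ multiplies a coefficient by an arbitrary positive number. So for some $X_0$ the functions $v(x,z)$ and $v(2X_0-x,z)$ have the same coefficient. Their difference is the difference of the solutions $w(x,z)$ and $w(2X_0-x,z)$, and it cannot satisfy \eqref{asy}. Hence it is zero, and the wave is symmetric about $X_0$. \qed

\end{document}
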